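# Statistical Inference for Non-regular Functionals: Stretching the Ordinary Bootstrap by $1+\sqrt2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The bootstrap is inconsistent for non-differentiable functionals, such as the maximin effect in multi-source regression. We show that it still gives valid inference after one universal correction: multiply the deviations in the basic bootstrap interval by $1+\sqrt2$ and halve the tail levels. The corrected interval is asymptotically valid for every Hadamard directionally differentiable functional, up to an arbitrarily small enlargement if the limit law has atoms. No other multiplier has this property. A variant with correlated replicates has asymptotically exact coverage. For convex functionals of a mean, validity is uniform over all functionals in dimension $d$ with $d\log n=o(n)$, and this range is optimal. We also obtain uniformly valid confidence sets for M-estimation and group distributionally robust optimization, without curvature or margin conditions. For maximin effects with $L$ groups, the sampling method of Guo (2020) can require $e^{\Omega(L)}$ resamples. Ours has limiting coverage exactly 95% with 39 resamples at every fixed parameter, including singular ones.

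## 1 Introduction

### 1.1 Problem formulation

Many inference targets have the form $f(\theta)$, where $\theta$ has an asymptotically normal estimator $\hat\theta$ and $f$ is not differentiable. Examples are a parameter on a boundary, the largest of several means, and the value or solution of a constrained optimization problem. The ordinary bootstrap is inconsistent for such targets (Dümbgen, 1993; Andrews, 2000; Fang and Santos, 2019). The usual remedies use a vanishing subsample fraction or estimate the local structure of $f$.

Guo (2020) met this problem for the maximin effect of Meinshausen and Bühlmann (2015). He proposed a general remedy: recompute the estimator on $M$ perturbed inputs and take a union of intervals. His guarantee lets $M\to\infty$, so that some perturbation nearly cancels the estimation error. Such a cancellation takes a number of draws that is exponential in the dimension.

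We ask whether a fixed number of ordinary bootstrap replicates suffices for valid non-regular inference, when $f$ is used only through its values at the estimate and at the replicates.

### 1.2 Our results and contribution

The answer is yes. Let $\hat\theta^{[1]},\dots,\hat\theta^{[M]}$ be bootstrap replicates and define

$$T_c^{[m]}=f(\hat\theta)-c\,\{f(\hat\theta^{[m]})-f(\hat\theta)\},\qquad c_*=1+\sqrt2. \tag{1}$$

The quantiles of $T_c^{[m]}$ give the percentile interval for $c=-1$ and the basic interval for $c=1$. Our contributions are as follows.

1. The choice $c=c_*$ is valid for every directionally differentiable $f$, with each tail error at most twice its nominal value. A correlated version is asymptotically exact (Theorem 1).
2. For convex $f$, a related interval is valid uniformly in the parameter and in $f$, up to nearly linear dimension (Theorem 2). The proof uses a central limit theorem with small relative error in every norm (Lemma 2).
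3. Uniform validity also holds for suprema of means over function classes (Theorem 3). This gives confidence sets for minimizers and saddle points, including cube-root problems (Corollary 1).
4. The constant and the dimension range are sharp, and uniformity can fail without convexity (Theorem 4).
5. For maximin effects, a fixed number of resamples replaces an exponential number, and no eigenvalue condition is needed (Proposition 1 and Theorem 5).

### 1.3 Related works

Dümbgen (1993) found the random limit of the bootstrap for directionally differentiable maps, which is our starting point. Consistent alternatives include his rescaled bootstrap, subsampling (Politis and Romano, 1994), derivative estimation (Fang and Santos, 2019), the numerical delta method (Hong and Li, 2018), and the empirical likelihood method of Namkoong (2026). Subsampling need not be uniformly valid (Andrews and Guggenberger, 2010). Fang and Santos and Hong and Li use convexity to obtain local or uniform one-sided validity, and we use it for the same purpose. These methods estimate the limit law, whereas ours does not. Cavaliere and Georgiev (2020) study other settings where a bootstrap with a random limit remains valid.

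For cube-root estimators, Cattaneo, Jansson and Nagasawa (2020) repair the bootstrap by reshaping the objective. Takatsu and Kuchibhotla (2025) construct uniformly valid confidence sets for minimizers by sample splitting, under weaker complexity conditions than ours. Corollary 1 uses the full sample and unmodified bootstrap replicates.

Several ingredients are borrowed. Formula (1) is a two-point extrapolation, as in the generalized jackknife (Schucany, Gray and Owen, 1971); see also the multiscale bootstrap of Shimodaira (2002). Our correlated replicates adapt the exchangeable sampler of Besag and Clifford (1989). Factor-two guarantees without joint exchangeability are given by Barber and Ramdas (2026), extending Meng (1994). Paul and Kuchibhotla (2026) study a fixed number of replicates when the bootstrap is consistent. Our proof of Lemma 2 uses Stein kernel interpolation, as in Ledoux, Nourdin and Peccati (2015); see Bonis (2020) for Euclidean bounds. The new observation is that the failing bootstrap, after rescaling, is a reversible Gaussian Markov step, and that the resulting rank test can be inverted without knowing $\theta$.

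**Notations.** We write $\|\cdot\|$ for the Euclidean or spectral norm, $x_+=\max(x,0)$, and $A_+$ for the positive semidefinite part of a symmetric matrix. The simplex in $\mathbb R^L$ is $\Delta^L$. Weak convergence is denoted by $\Rightarrow$, with outer probabilities where needed. The constant $C$ may change between appearances. The integers $M$ and $1\le k\le M/2$ are fixed, and

$$\alpha=k/(M+1).$$

## 2 Non-regular Targets: Maximin Effects and Optimality Gaps

### 2.1 Maximin effects

Consider $L$ linear models with coefficient matrix $B=(b^{(1)},\dots,b^{(L)})$, and a target population whose covariates have second moment matrix $\Sigma^{\mathbb Q}\succ0$. Put $\Gamma=B^\top\Sigma^{\mathbb Q}B$. The maximin effect is $\beta^*=B\gamma^*$, where $\gamma^*$ is any minimizer of $\gamma^\top\Gamma\gamma$ over $\Delta^L$ (Guo, 2020, Proposition 1). All minimizers give the same $\beta^*$.

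For a loading $w$, let $a=B^\top w$ and $\theta=(\Gamma,a)$. Then

$$w^\top\beta^*=f(\theta),\qquad f(A,x)=x^\top\gamma(A), \tag{2}$$

where $\gamma(A)$ is the minimizer of $\gamma^\top A_+\gamma$ over $\Delta^L$ with the least norm.

### 2.2 Optimality gaps

A solution map is rarely convex in the data, but the optimality gap of a fixed candidate often is. For the maximin weights, the gap

$$W_\gamma(A)=\gamma^\top A\gamma-\min_{\gamma'\in\Delta^L}\gamma'^\top A\gamma' \tag{3}$$

is nonnegative and convex in $A$, and $W_{\gamma^*}(\Gamma)=0$.

More generally, let $O=(O^{(1)},\dots,O^{(L)})\sim P$ contain one observation from each group. Given losses $\ell_s\in[0,1]$, let $R_l(s;Q)=\mathbf E_Q\,\ell_s(O^{(l)})$. Group distributionally robust optimization minimizes $\max_lR_l(s;P)$. Its duality gap

$$W_{(s,\gamma)}(Q)=\max_lR_l(s;Q)-\inf_{s'}\sum_l\gamma_lR_l(s';Q) \tag{4}$$

is a nonnegative supremum of means. At $Q=P$ it vanishes exactly at the saddle points. The case $L=1$ is M-estimation with an arbitrary bounded loss.

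## 3 Statistical Inference Challenges: Exponential Sampling Size

Guo's method draws $\hat\Gamma^{[m]}$ from a normal law centered at $\hat\Gamma$. The covariance of its lower triangle is $\hat{\mathbf V}+d_0I/n$, where $\hat{\mathbf V}$ is the estimated covariance and $d_0=\max\{0.2\,n\max_{i,j}|\hat{\mathbf V}_{ij}|,1\}$. After screening the draws, the method takes the union of the Wald intervals centered at $\hat a^\top\gamma(\hat\Gamma^{[m]})$.

**Proposition 1.** *For each even $L$ there is a Gaussian regression model with $L+1$ covariates, known $\Sigma^{\mathbb Q}=I$, $\|b^{(l)}\|^2\le5$, $\|w\|=1$ and $\lambda_{\min}(\Gamma)=1$, in which this interval, based on least squares, satisfies*

$$\limsup_{n\to\infty}\mathbf P(w^\top\beta^*\text{ is covered})\le CMe^{-c_0L}.$$

*Here $c_0>0$ is absolute and $C$ depends only on the nominal level.*

This is compatible with Guo's theorem, which first lets $M\to\infty$.

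The obstruction also suggests the remedy. Many weakly active constraints give the estimator a bias $\mu$ that dominates its fluctuations. An ordinary replicate carries twice the noise variance, so its bias is $\sqrt2\mu$, and it lies farther from the truth. The identity $\mu-c_*(\sqrt2\mu-\mu)=0$ leads to (1). We will show that this correction controls both tails, whether or not bias dominates.

## 4 Stretched Bootstrap Inference Methods

**General functionals.** Let ${\rm CI}(c)$ be the closed interval from the $k$-th smallest to the $k$-th largest of the $T_c^{[m]}$. We propose ${\rm CI}(c_*)$.

**Exact coverage.** Fix $\kappa>1$, draw one extra replicate $\hat\theta^{[0]}$, and put

$$\hat\theta^{[m]}_\kappa=\hat\theta+\sqrt{\kappa-1}\,(\hat\theta^{[0]}-\hat\theta)+\sqrt{\kappa^2-\kappa}\,(\hat\theta^{[m]}-\hat\theta). \tag{5}$$

Let ${\rm CI}^{\rm ex}_\kappa$ be ${\rm CI}(1/(\kappa-1))$ computed from these points. Throughout, $f$ is assumed to be defined wherever it is evaluated.

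**Convex functionals.** Let $\hat q$ be the positive part of the $k$-th largest of the differences $f(\hat\theta^{[m]})-f(\hat\theta)$. Define

$${\rm CI}^{\rm cvx}(c)=[\,f(\hat\theta)-c\hat q,\ f(\hat\theta)+\hat q\,]. \tag{6}$$

**Solutions of optimization problems.** Given gaps $W_t$ as in (3) or (4) and a tolerance $\epsilon_n\ge0$, define

$$\hat{\mathcal C}=\Big\{t:\ \tfrac75\,W_t(\hat\theta)\le W_t(\hat\theta^{[m]})+\epsilon_n\ \text{ for at least }k\text{ indexes }m\Big\}. \tag{7}$$

The number $7/5$ is a convenient value below $\sqrt2$.

## 5 Theoretical Justification

### 5.1 All directionally differentiable functionals

Let $\theta$ be a fixed point of a Banach space.

**(A1)** $\sqrt n(\hat\theta-\theta,\hat\theta^{[0]}-\hat\theta,\dots,\hat\theta^{[M]}-\hat\theta)\Rightarrow(G,G^{[0]},\dots,G^{[M]})$, where the limits are independent copies of a tight centered Gaussian element.

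**(A2)** There are a measurable function $g$ and a Borel set $\mathbb D_0$ with $\mathbf P(G\in\mathbb D_0)=1$ such that
$$\{f(\theta+t_nz_n)-f(\theta)\}/t_n\to g(z)$$
whenever $t_n\downarrow0$, $z_n\to z\in\mathbb D_0$, and $\theta+t_nz_n$ is in the domain of $f$.

Condition (A1) says that the bootstrap works for $\hat\theta$ itself. It holds, for example, for the empirical measure on a Donsker class. Condition (A2) follows from Hadamard directional differentiability tangentially to the support of $G$. The derivative $g$ need not be linear, convex or known.

**Theorem 1.** *Suppose (A1) and (A2) hold.*

*(a) For every $\eta>0$,*
$$\liminf_{n\to\infty}\mathbf P\big({\rm dist}(f(\theta),{\rm CI}(c_*))\le\eta/\sqrt n\big)\ge1-4\alpha .$$
*If $g(G)$ has no atoms, this also holds for $\eta=0$.*

*(b) If $g(G)$ has no atoms, then $\mathbf P(f(\theta)\in{\rm CI}^{\rm ex}_\kappa)\to1-2\alpha$ for every fixed $\kappa>1$.*

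*(c) Both intervals have length $O_P(n^{-1/2})$. If $g$ is linear and $g(G)$ is nondegenerate, the ratio of the lengths of ${\rm CI}^{\rm ex}_\kappa$ and ${\rm CI}(1)$ tends to $\sqrt{\kappa/(\kappa-1)}$ in probability.*

For 95% coverage, $M=79$ suffices in (a) and $M=39$ in (b). With $\kappa=10$, the exact interval is about 5.4% longer than the basic interval at differentiable points. A larger $\kappa$ evaluates $f$ farther from $\theta$, so the limit may be approached more slowly.

### 5.2 Uniform validity for all convex functionals

Theorem 1 concerns a fixed parameter. In Theorems 2 and 3, the distribution, the dimension and the functional may all change with $n$. Their conclusions are therefore uniform.

Let $O_1,\dots,O_n\in\mathbb R^d$ be i.i.d. with mean $\theta$ and covariance $\Sigma\succ0$. Let $\hat\theta$ be their average, and use Efron's bootstrap. Put $Y=\Sigma^{-1/2}(O_1-\theta)$.

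**(A3)** For some $R_n$ with $R_n^2\log n=o(n)$,
$$n\mathbf P(\|Y\|>R_n)\to0,\qquad \|\mathbf E\,YY^\top\mathbf 1\{\|Y\|>R_n\}\|\to0.$$

If $\|Y\|^2\le Cd$, or if $Y$ is sub-gaussian with a bounded constant, (A3) holds whenever $d\log n=o(n)$.

**Theorem 2.** *Under (A3), for every $c>c_*$,*

$$\liminf_{n\to\infty}\ \inf_{f:\mathbb R^d\to\mathbb R\ \text{convex}}\ \mathbf P\big(f(\theta)\in{\rm CI}^{\rm cvx}(c)\big)\ge1-3\alpha .$$

*The left endpoint contributes at most $2\alpha$ to the error and the right endpoint at most $\alpha$. If instead $\hat\theta\sim\mathcal N(\theta,\Omega)$ and the replicates are drawn from $\mathcal N(\hat\theta,\Omega)$, these bounds hold non-asymptotically, for $c=c_*$ and every $d$.*

No Lipschitz, smoothness or anti-concentration condition is imposed on $f$.

### 5.3 Uniform validity for suprema of means

Now let $\theta=P$, let $\hat\theta=P_n$ be the empirical measure of an i.i.d. sample, and use Efron's bootstrap. Let $f(Q)=\sup_{h\in\mathcal H}Qh$ for a pointwise measurable class with $|h|\le1$.

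**(A4)** For some $v$ with $\log n\le v=o(n^{1/7})$, there are $p\le e^v$ nonrandom functions $h_j\in\mathcal H$ such that
$$\sup_{h\in\mathcal H}\min_{j\le p}\,(P+P_n)|h-h_j|=O_P(v/n).$$

One can take $v\asymp V\log n$ for classes that are Lipschitz in a bounded $V$-dimensional parameter. The same holds for indicator classes of VC dimension $V$, by the standard covering and relative deviation bounds.

**Theorem 3.** *Suppose (A4) holds and $n\epsilon_n/v^4\to\infty$. Then ${\rm CI}^{\rm cvx}(c_*)$, enlarged by $\epsilon_n$ on each side, has asymptotic coverage at least $1-3\alpha$. The left endpoint contributes at most $2\alpha$ to the error and the right endpoint at most $\alpha$.*

The variances of the functions may be arbitrarily small. For fixed $V$, the tolerance $\epsilon_n=(\log n)^5/n$ always suffices.

### 5.4 Sharpness

**Theorem 4.** *Consider Efron's bootstrap of a sample mean.*

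*(a) Let $O_i\sim\mathcal N(0,I_d)$ and $f=\|\cdot\|$. For each real $c\ne c_*$, the coverage of ${\rm CI}(c)$ as $n\to\infty$ is at most $CMe^{-c_1d}$, where $C,c_1>0$ depend only on $c$. The same holds for ${\rm CI}^{\rm cvx}(c)$ if $0\le c<c_*$.*

*(b) There are distributions with $\|Y\|^2=d$ and $d\log n/n\to2$, and convex functions $f$, for which the coverage of ${\rm CI}^{\rm cvx}(c)$ tends to zero for every $c$.*

*(c) For each $\delta>0$ there are a piecewise linear $f$ on $\mathbb R^2$ and a sequence of Gaussian means along which every ${\rm CI}(c)$ has limiting coverage at most $\delta$.*

## 6 Applications: Robust Optimization and Maximin Effects

For the set (7), write $\Delta(t)=W_t(\theta)$ and

$$D=\max_\vartheta\sup_t\{|W_t(\vartheta)-\Delta(t)|-\Delta(t)/10\},$$

where $\vartheta$ ranges over $\hat\theta$ and its $M$ replicates.

**Corollary 1.** *Let $(s^*,\gamma^*)$ be a saddle point in (4). Suppose that the functions $\ell_{s^*}(o^{(l)})-\sum_j\gamma^*_j\ell_s(o^{(j)})$, indexed by $(l,s)$, satisfy the conditions of Theorem 3. Then*

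$$\liminf_n\mathbf P\big((s^*,\gamma^*)\in\hat{\mathcal C}\big)\ge1-2\alpha,\qquad \sup_{t\in\hat{\mathcal C}}\Delta(t)\le15D+7\epsilon_n .$$

*For $L=1$, we have $D\le2D'$, where*
$$D'=\max_\vartheta\sup_s\{|(\vartheta-P)(\ell_s-\ell_{s^*})|-\Delta(s)/10\}.$$

The quantity $D'$ is the localized supremum used in standard excess risk bounds, taken over the sample and its replicates. Thus the set inherits those rates without using any knowledge of them. The corollary covers Manski's maximum score estimator without a margin condition. For Lipschitz losses and $L$ groups, one can take $v\asymp V\log n+\log L$.

We return to the maximin effect (2), with $L$ fixed.

**(A5)** $\sqrt n(\hat\theta-\theta)\Rightarrow\mathcal N(0,\Omega)$ with $\Omega\succ0$, and $\hat\Omega\to\Omega$ in probability. The replicates are drawn from $\mathcal N(\hat\theta,\hat\Omega/n)$.

Symmetric matrices are identified with their lower triangles. A singular $\Omega$ can be made nonsingular by adding small independent $\mathcal N(0,\delta I/n)$ noise to $\hat\theta$. With this device, (A5) holds for least squares with a fixed number of covariates under the usual moment conditions. In high dimensions it is the joint form of the marginal normal approximations in Guo (2020), and we take it as an assumption.

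Using the gaps (3) and $\epsilon_n=0$, define

$${\rm CI}^{\rm un}=\bigcup_{\gamma\in\hat{\mathcal C}}\Big[\hat a^\top\gamma\pm z_{\alpha/2}\sqrt{\gamma^\top\hat\Omega_{aa}\gamma/n}\Big],$$

where $\hat\Omega_{aa}$ is the block for $\hat a$ and $z_{\alpha/2}$ is the upper normal quantile.

**Theorem 5.** *Suppose (A5) holds.*

*(a) For every fixed $\theta$, whether or not $\Gamma$ is singular, $\mathbf P(w^\top\beta^*\in{\rm CI}^{\rm ex}_\kappa)\to1-2\alpha$, and the length is $O_P(n^{-1/2})$.*

*(b) Let $\theta$ vary with $n$, with $w^\top(\Sigma^{\mathbb Q})^{-1}w$ bounded. Then ${\rm CI}^{\rm un}$ has asymptotic coverage at least $1-3\alpha$ and diameter*
$$O_P\big(n^{-1/2}+\min\{n^{-1/4},\,(n\lambda_{\min}(\Gamma))^{-1/2}\}\big).$$

Part (a) requires $M+1$ convex quadratic programs. Part (b) involves possibly indefinite programs, and we make no running time claim for it. For comparison, Guo's guarantee needs $M\to\infty$ and $\lambda_{\min}(\Gamma)>0$, and his length bound scales as $1/(\sqrt n\lambda_{\min}(\Gamma))$.

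## 7 Conclusion and Discussions

For directionally differentiable functionals, the inconsistency of the bootstrap can be repaired by one constant that does not depend on the problem. Convexity, either of the functional or of an optimality gap, makes the repair uniform. We do not know whether the factor two in the tail level is the best possible for ordinary replicates. We have also not studied the finite-sample choice of $\kappa$.

# Supplement

## A A Rank Inequality and the Proof of Theorem 1

Let $\mathcal R(y_0;y_m)$ denote the event that fewer than $k$ of $y_1,\dots,y_M$ are at least $y_0$. For independent copies of a tight centered Gaussian element, put

$$V^{[m]}=\frac{G+G^{[m]}}{\sqrt2},\qquad V_\kappa^{[m]}=\frac{G+\sqrt{\kappa-1}\,G^{[0]}+\sqrt{\kappa^2-\kappa}\,G^{[m]}}{\kappa}.$$

Each has the law of $G$. Their correlations with $G$ are $\rho=1/\sqrt2$ and $\rho=1/\kappa$. Nelson's hypercontractive inequality gives, for either choice of $V$ and every Borel set $A$,

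$$\mathbf P(G\in A,\ V\in A)\le\mathbf P(G\in A)^{2/(1+\rho)}. \tag{8}$$

**Lemma 1.** *Let $g$ be any measurable real function.*

*(i) The event $\mathcal R(g(G);g(V^{[m]}))$ has probability at most $2\alpha$.*

*(ii) If $g(G)$ has no atoms, then $g(G)\ne g(V^{[m]})$ almost surely. Moreover, $g(G),g(V_\kappa^{[1]}),\dots,g(V_\kappa^{[M]})$ are exchangeable and almost surely distinct.*

*Proof.* Write $V=V^{[1]}$ and $\pi(z)=\mathbf P(g(V)\ge g(z)\mid G=z)$. Let $A=\{\pi\le u\}$. The pair $(G,V)$ has the law of

$$(\sqrt\rho H+\sqrt{1-\rho}\,H_1,\ \sqrt\rho H+\sqrt{1-\rho}\,H_2),$$

where $H,H_1,H_2$ are independent copies of $G$. These two variables are i.i.d. given $H$. Jensen's inequality and then symmetry give

$$\mathbf P(G\in A)^2\le\mathbf P(G\in A,V\in A)\le2\mathbf P(G\in A,\ g(V)\ge g(G))\le2u\,\mathbf P(G\in A).$$

Hence $\mathbf P(\pi(G)\le u)\le2u$. Given $G$, the number of $m$ with $g(V^{[m]})\ge g(G)$ is binomial with parameters $M$ and $\pi(G)$. Let $U_{(k)}$ be the $k$-th smallest of $M$ independent uniform variables. The probability in (i) equals $\mathbf P(\pi(G)<U_{(k)})$, which is at most $2\mathbf EU_{(k)}=2\alpha$.

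For (ii), every pair among $G,V_\kappa^{[1]},\dots,V_\kappa^{[M]}$ has correlation $1/\kappa$, so this Gaussian family is exchangeable. Partition the line into $J$ intervals of probability $1/J$ under $g(G)$. By (8), each tie has probability at most $J^{1-2/(1+\rho)}$, which tends to zero. ∎

**Proof of Theorem 1.** Apply (A2) with $t_n=1/\sqrt n$ for the estimate and $t_n=\sqrt{2/n}$ for the replicates. The extended continuous mapping theorem (van der Vaart and Wellner, 1996, Theorem 1.11.1) gives, jointly,

$$\sqrt n\{f(\hat\theta)-f(\theta)\}\Rightarrow g(G),\qquad \sqrt n\{f(\hat\theta^{[m]})-f(\theta)\}\Rightarrow\sqrt2\,g(V^{[m]}). \tag{9}$$

Since $1+c_*=\sqrt2c_*$,

$$\sqrt n\{T^{[m]}_{c_*}-f(\theta)\}\Rightarrow(1+c_*)\{g(G)-g(V^{[m]})\}.$$

The $k$-th smallest of these limits is positive exactly on $\mathcal R(g(G);g(V^{[m]}))$. By the portmanteau theorem and Lemma 1(i), the left endpoint exceeds $f(\theta)+\eta/\sqrt n$ with limiting probability at most $2\alpha$. Replacing $g$ by $-g$ handles the right endpoint. Without atoms the limits are almost surely nonzero, so $\eta=0$ is allowed. This proves (a).

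For the points (5), use $t_n=\kappa/\sqrt n$. The limits become

$$\frac\kappa{\kappa-1}\{g(G)-g(V^{[m]}_\kappa)\}.$$

By Lemma 1(ii), the rank of $g(G)$ is uniform on $M+1$ values. The interval misses for $2k$ of these ranks, which proves (b).

The length bounds follow from tightness. For linear $g$, the part of the last limit that depends on $m$ is $-\sqrt{\kappa/(\kappa-1)}\,g(G^{[m]})$. For ${\rm CI}(1)$ it is $-g(G^{[m]})$. This proves (c). ∎

## B Proof of Theorem 2

In this section $G$ and the $G^{[m]}$ are standard normal vectors in $\mathbb R^d$. For any norm $N$, Jensen's inequality gives

$$\mathbf EN(AG)\le\|A\|\,\mathbf EN(G),\qquad N(x)\le\sqrt{\pi/2}\,\|x\|\,\mathbf EN(G). \tag{10}$$

For the first bound, write $\|A\|G$ in law as $AG$ plus an independent centered Gaussian vector. For the second, condition on the component of $G$ along $x$.

### B.1 Gaussian approximation in every norm

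**Lemma 2.** *Let $Y_1,\dots,Y_n$ be i.i.d. and centered, with $\|Y_i\|\le R$ and $n\ge\max(d,3)$. Suppose that $\eta=(R^2\log n/n)^{1/4}\le1$ and $\delta=\|{\rm Cov}(Y_1)-I\|\le1$. For every norm $N$, the sum $S=n^{-1/2}\sum_iY_i$ can be coupled with $G$ so that*

$$\mathbf EN(S-G)\le C(\eta+\delta)\,\mathbf EN(G),$$

*where $C$ is absolute.*

*Proof.* Put $y_i=Y_i/\sqrt n$ and $X=S+\eta H$, where $H$ is an independent standard normal vector. Let $F$ be a smooth vector field with bounded derivative. Since $y_i$ is centered and independent of $X-y_i$,

$$\mathbf E\langle y_i,F(X)\rangle=\mathbf E\int_0^1y_i^\top\nabla F(X-uy_i)\,y_i\,du=\mathbf E\,[\omega_i\,y_i^\top\nabla F(X)y_i].$$

The second equality shifts the Gaussian vector $H$, which produces the weights

$$\omega_i=\int_0^1\exp\Big(-\frac{u\langle y_i,H\rangle}{\eta}-\frac{u^2\|y_i\|^2}{2\eta^2}\Big)du .$$

Summing over $i$ and integrating by parts in $H$, we obtain

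$$\mathbf E\langle X,F(X)\rangle=\mathbf E\langle\tau,\nabla F(X)\rangle,\qquad \tau=\eta^2I+\sum_i\omega_iy_iy_i^\top. \tag{11}$$

We next bound $\tau-I$. Given the $y_i$, each $\langle y_i,H\rangle/\eta$ is normal with variance at most $\sigma^2=\eta^2/\log n$. Let $\Xi=\max_i|\langle y_i,H\rangle|/\eta+\sigma^2/2$. Then $\max_i|\omega_i-1|\le e^\Xi-1$. With $q=(\log n)/\eta\ge1$,

$$\mathbf E_He^\Xi\le e^{\sigma^2/2}\big(2ne^{q^2\sigma^2/2}\big)^{1/q}\le e^{3\eta}.$$

The matrix Bernstein inequality (Tropp, 2015) gives

$$\mathbf E\Big\|\sum_iy_iy_i^\top-{\rm Cov}(Y_1)\Big\|\le C\Big(\sqrt{\frac{R^2\log 2d}{n}}+\frac{R^2\log 2d}{n}\Big)\le C\eta^2. \tag{12}$$

Since the matrices $y_iy_i^\top$ are positive semidefinite,
$$\Big\|\sum_i(\omega_i-1)y_iy_i^\top\Big\|\le\max_i|\omega_i-1|\,\Big\|\sum_iy_iy_i^\top\Big\|.$$
Together these bounds give $\mathbf E\|\tau-I\|\le\delta+C\eta$.

Let $h$ be 1-Lipschitz for $N$. By mollification we may assume that it is smooth with a bounded Hessian. Put $X_t=\sqrt tX+\sqrt{1-t}\,G$, with $G$ independent of everything else. By (11) and integration by parts in $G$,

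$$\frac d{dt}\mathbf Eh(X_t)=\frac12\mathbf E\langle\tau-I,\nabla^2h(X_t)\rangle=\frac{\mathbf E\langle(\tau-I)G,\nabla h(X_t)\rangle}{2\sqrt{1-t}}.$$

We have $|\langle x,\nabla h\rangle|\le N(x)$. Integrating over $t$ and using (10) gives
$$|\mathbf Eh(X)-\mathbf Eh(G)|\le\mathbf E\|\tau-I\|\,\mathbf EN(G).$$
Also $|\mathbf Eh(X)-\mathbf Eh(S)|\le\eta\,\mathbf EN(G)$. Kantorovich–Rubinstein duality completes the proof. ∎

Now put $S=\sqrt n\,\Sigma^{-1/2}(\hat\theta-\theta)$ and $S^{[m]}=\sqrt n\,\Sigma^{-1/2}(\hat\theta^{[m]}-\hat\theta)$. Condition (A3) implies the following property.

**(★)** For any norms $N=N_n$ with $\mathbf EN(G)$ bounded, there are couplings with independent $G,G^{[1]},\dots,G^{[M]}$ under which $N(S-G)$ and every $N(S^{[m]}-G^{[m]})$ tend to zero in probability.

To see this, condition the law of $Y$ on $\|Y\|\le R_n$. This changes the law of the sample by $o(1)$ in total variation. By Cauchy–Schwarz, the new mean has norm $O(\mathbf P(\|Y\|>R_n)^{1/2})=o(n^{-1/2})$, so its effect on $S$ is negligible by (10). The new covariance is $I+o(1)$ in spectral norm. Taking traces shows that $d\le n$ eventually.

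Lemma 2 now couples $S$ with $G$. By (12) and $R_n^2/n\to0$, the empirical covariance is $I+o_P(1)$. The centered observations have norm at most $2R_n$. We can therefore apply Lemma 2 to each $S^{[m]}$, conditionally on the data and $G$, and independently over $m$. The conditional law of the $G^{[m]}$ is then a product of standard normal laws, which proves (★).

### B.2 A norm adapted to a convex set

**Lemma 3.** *Let $K$ be closed and convex with $\mathbf P(G\in K)\ge\beta>0$. There are a point $z$ and a norm $N$ such that*

$$\|z\|\le\beta^{-1/2},\qquad \mathbf EN(G)\le7\beta^{-3/2},\qquad z+\{N\le1\}\subset K.$$

*Proof.* Take $z=\mathbf E(G\mid G\in K)$. Cauchy–Schwarz gives the bound on $\|z\|$. For a unit vector $e$, the conditional density of $\langle e,G\rangle$ is at most $1/(2\beta)$. Its mean is therefore at least $\beta$ below its essential supremum. Hence $K$ contains the Euclidean ball of radius $\beta$ about $z$.

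It follows that the gauge $p$ of $K-z$ is $\beta^{-1}$-Lipschitz. The Gaussian Poincaré inequality gives ${\rm Var}\,p(G-z)\le\beta^{-2}$. Since $\mathbf P(p(G-z)\le1)\ge\beta$, Chebyshev's inequality gives $\mathbf Ep(G-z)\le1+\beta^{-3/2}$. Thus $\mathbf Ep(G)\le3\beta^{-3/2}$. Take $N(x)=p(x)+p(-x)+\|x\|/\sqrt d$. ∎

### B.3 Coverage property

The rest of the proof uses only (★). Take any sequence of convex functions $f$, and put

$$\phi(z)=f(\theta+\Sigma^{1/2}z/\sqrt n)-f(\theta).$$

Convexity and $\phi(0)=0$ give

$$\phi(\lambda z)\ge\lambda\phi(z)\quad\text{for }\lambda\ge1. \tag{13}$$

**Left endpoint.** Let $\mathcal F$ be the event that the left endpoint exceeds $f(\theta)$. On $\mathcal F$ we have $\phi(S)>0$, and fewer than $k$ indexes satisfy $\phi(S+S^{[m]})\ge(1+1/c)\phi(S)$. By (13),

$$\mathcal F\subset\{\phi(S)>0\}\cap\mathcal R(\phi(S);\phi(U^{[m]})),\qquad U^{[m]}=\frac{S+S^{[m]}}{1+1/c}. \tag{14}$$

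In the Gaussian model with $c=c_*$, replace $\Sigma^{1/2}/\sqrt n$ by $\Omega^{1/2}$. Then $S=G$ and $U^{[m]}=V^{[m]}$, and Lemma 1 gives $\mathbf P(\mathcal F)\le2\alpha$.

For $c>c_*$, define $b\in(0,1)$ by $b^2=(1+1/c)/\sqrt2$. Fix $\beta\in(0,1)$ and choose $u\ge0$ with

$$\mathbf P(\phi(G/2)_+<u)\le\beta\le\mathbf P(\phi(G/2)_+\le u).$$

Apply Lemma 3 to $K=\{x:\phi(x/2)\le u\}$, and note that $\phi\le u/2$ on $K/4$. After rescaling, we obtain $z_0$ and $N$ such that $\|z_0\|\le\beta^{-1/2}$, $\mathbf EN(G)\le28\beta^{-3/2}$, and $\phi\le u/2$ on $z_0+\{N\le1\}$.

The convex function $\psi=\max(\phi,u/2)$ attains its minimum on this ball and at the origin. For $r\ge0$ and $t>0$ with $r+t\le1$, it follows that

$$N(x-y)\le t\quad\Longrightarrow\quad\psi(ry+tz_0)\le\psi(x). \tag{15}$$

Indeed, $ry+tz_0$ is the convex combination $rx+t\{z_0+r(y-x)/t\}+(1-r-t)\cdot0$.

Fix $0<t\le\min(1-b,1/2)$. By (★), with probability tending to one, $N(S-G)\le bt$ and $N(U^{[m]}-V^{[m]}/b^2)\le t$ for all $m$. Three applications of (15), with $r=1/2$, $b$ and $b$, then give

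$$\psi(G/2+tz_0)\le\psi(S)\le\psi\Big(\frac{G-tz_0}b\Big),\qquad \psi\Big(\frac{V^{[m]}+btz_0}{b}\Big)\le\psi(U^{[m]}). \tag{16}$$

Suppose that $\mathcal F$ and (16) hold. There are two cases.

* If $\phi(S)<u$, then $u>0$ and $\psi(S)<u$. Hence $\phi(G/2+tz_0)_+<u$.
* If $\phi(S)\ge u$, then $\psi(S)=\phi(S)>u/2$. With $g=\psi(\cdot/b)$, relations (14) and (16) imply the event $\mathcal R\big(g(G-tz_0);g(V^{[m]}+btz_0)\big)$.

Without the shifts by multiples of $z_0$, these two events have probabilities at most $\beta$ and $2\alpha$. Translating a standard normal vector by $x$ changes its law by at most $\|x\|$ in total variation. The shifts here are translations of $(G,G^{[1]},\dots,G^{[M]})$ of length at most $C\sqrt M\,t\|z_0\|$. Therefore

$$\limsup_n\mathbf P(\mathcal F)\le2\alpha+\beta+C\sqrt M\,t\beta^{-1/2}.$$

Let $t\to0$ and then $\beta\to0$.

**Right endpoint.** If this endpoint is below $f(\theta)$, fewer than $k$ indexes satisfy $\phi(S+S^{[m]})\ge0$. This is impossible if $0$ is a subgradient of $\phi$ at the origin. Otherwise, let $e$ be the unit vector along a subgradient. The miss implies $\mathcal R(-\langle e,S\rangle;\langle e,S^{[m]}\rangle)$.

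By (★) with $N(x)=|\langle e,x\rangle|+\|x\|/\sqrt d$, these $M+1$ variables converge to independent standard normal variables. The event thus has limiting probability $\alpha$. In the Gaussian model its probability is exactly $\alpha$. ∎

## C Proofs of Theorem 3 and Corollary 1

We use the following consequence of Chernozhukov, Chetverikov and Kato (2017, Propositions 2.1 and 4.3). Let $X_i\in\mathbb R^p$ be i.i.d. and centered, with unit coordinate variances. Suppose that

$$\mathbf E|X_{ij}|^{2+r}\le B_n^r\ \ (r=1,2),\qquad \mathbf Ee^{|X_{ij}|/B_n}\le2,\qquad B_n^2\log^7(pn)=o(n).$$

Then the law of $n^{-1/2}\sum_iX_i$ differs from $\mathcal N(0,{\rm Cov}\,X_1)$ by $o(1)$, uniformly over rectangles. The same holds in probability for the conditional law of the centered Efron bootstrap sum.

**Step 1: reduction to a finite maximum.** The largest multiplicity in a bootstrap sample is $O_P(\log n)$. By (A4), replacing $\mathcal H$ by $\{h_j\}$ changes $f$ by $O_P(v^2/n)=o_P(\epsilon_n)$ at $P$, at $P_n$ and at every replicate.

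The assumptions allow us to choose $\sigma\le1$ such that $n\sigma^2/v^7\to\infty$ and $\sigma\sqrt{v/n}=o(\epsilon_n)$. Attach independent random signs $\varepsilon_{ij}$ to observation $i$, and set

$$Y_{ij}=h_j(O_i)-Ph_j+\sigma\varepsilon_{ij}.$$

Let $S=n^{-1/2}\sum_iY_i$, and let $S^{[m]}$ be its centered bootstrap version with the given resampling indexes. Define

$$\phi(z)=\max_j\{z_j+\sqrt n(Ph_j-\max_iPh_i)\}.$$

By Hoeffding's inequality, applied to the sample and then conditionally to each replicate, the signs contribute $O_P(\sigma\sqrt v)$ to these sums in the maximum norm. Thus, up to $o_P(\sqrt n\epsilon_n)$, the scaled errors of $f(P_n)$ and of its replicates are $\phi(S)$ and $\phi(S+S^{[m]})$.

The function $\phi$ satisfies (13). Outside an event of vanishing probability, a miss by the enlarged left endpoint therefore implies $\mathcal R(\Phi_0;\Phi_m)$, where

$$\Phi_0=\phi(S),\qquad\Phi_m=\phi\big((S+S^{[m]})/\sqrt2\big).$$

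**Step 2: joint Gaussian approximation.** Let $G$ and the $G^{[m]}$ be independent with law $\mathcal N(0,{\rm Cov}\,Y_1)$. After standardizing the coordinates, the cited result applies with $B_n=C/\sigma$.

The sublevel sets of $\phi$ are rectangles. Conditionally on the augmented data, we may therefore replace each $S^{[m]}$ by $G^{[m]}$ in the joint distribution function of $\Phi$, with uniform error $o_P(1)$. The vector $(S,S+G^{[1]},\dots,S+G^{[M]})$ is again a normalized i.i.d. sum that satisfies the cited conditions. Hence the distribution function of $\Phi$ differs uniformly by $o(1)$ from that of

$$\Phi'=(\phi(G),\phi(V^{[1]}),\dots,\phi(V^{[M]})).$$

**Step 3: passage to ranks.** The distribution function $F_n$ of $\phi(G)$ is continuous, because every coordinate of $G$ has positive variance. Apply $F_n$ to each coordinate of $\Phi$ and $\Phi'$. The joint distribution functions remain uniformly close. Every subsequence thus has a further subsequence along which both vectors converge to the same $U\in[0,1]^{M+1}$.

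The coordinates of $U$ are uniform. By (8), $\mathbf P(U_0\in I,U_m\in I)\le|I|^{2/(1+\rho)}$ for open intervals $I$. As in Lemma 1, this gives $U_0\ne U_m$ almost surely. The probabilities of $\mathcal R(\Phi_0;\Phi_m)$ and $\mathcal R(\Phi'_0;\Phi'_m)$ therefore both converge to that of $\mathcal R(U_0;U_m)$. By Lemma 1, this limit is at most $2\alpha$.

For the right endpoint, let $j$ maximize $Ph_j$, so that $\phi(z)\ge z_j$. Up to vanishing probability, a miss implies $\mathcal R(-S_j;S_j^{[m]})$. The probability of this event tends to $\alpha$. ∎

**Proof of Corollary 1.** Let $f=W_{t^*}$ with $t^*=(s^*,\gamma^*)$, so that $f\ge0$ and $f(\theta)=0$. If $t^*\notin\hat{\mathcal C}$, then

$$\tfrac75f(\hat\theta)>f(\hat\theta^{[m]})+\epsilon_n\quad\text{for more than }M-k\text{ indexes}.$$

This implies $f(\hat\theta)-\frac52\hat q>\frac57\epsilon_n$. Since $5/2>c_*$, Theorem 3 with tolerance $\frac57\epsilon_n$ proves the coverage statement.

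For $t\in\hat{\mathcal C}$, the definition of $D$ gives
$$1.4\{0.9\Delta(t)-D\}\le1.1\Delta(t)+D+\epsilon_n,$$
and hence $\Delta(t)\le15D+7\epsilon_n$.

If $L=1$, then $W_s(Q)=Q(\ell_s-\ell_{s^*})+\sup_{s'}Q(\ell_{s^*}-\ell_{s'})$. The first term is within $\Delta(s)/10+D'$ of $\Delta(s)$, and the second lies in $[0,D']$. Thus $D\le2D'$. ∎

## D Proofs of Theorem 4 and Proposition 1

**Proof of Theorem 4.** (a) By (9),
$$\sqrt n\,T_c^{[m]}\Rightarrow(1+c)\|G\|-\sqrt2c\|V^{[m]}\|.$$
For each $\delta>0$, all these norms lie within $\delta\sqrt d$ of $\sqrt d$, except with probability $CMe^{-c_1d}$. The limits are then $\sqrt d\{1-c/c_*+O_c(\delta)\}$. For small $\delta$ they all have the same strict sign, so ${\rm CI}(c)$ misses zero. If $0\le c<c_*$, the sign is positive, and so is the left endpoint of (6).

(b) Take the uniform distribution on $d+1$ categories, represented by $d$ indicators. Then $\|Y\|^2=d$. Let $f$ be minus the smallest of the $d+1$ category probabilities, which is convex. Take $n=\lfloor\frac12d\log d\rfloor$. By the coupon collector theorem, some category is absent with probability tending to one. It is then absent from every replicate. The interval is $\{0\}$, whereas $f(\theta)=-1/(d+1)$.

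(c) Take $f(x)=(\tau x_1-|x_2|)_+$ with $\tau>0$, and $O_i\sim\mathcal N((n^{-1/2},0),I_2)$. Then $f(\theta)>0$. Each of the $M+1$ evaluations of $f$ is nonzero with limiting probability at most $C\tau$. If all of them vanish, the interval is $\{0\}$. Choose $\tau$ small. ∎

**Proof of Proposition 1.** Let $L=2J$. Take standard normal covariates with coordinates $0,\dots,L$, standard normal errors, and $n$ observations per group. With $e_0,\dots,e_L$ the standard basis, set

$$b^{(l)}=r_le_0+e_l,\qquad r_l=1+\mathbf 1\{l>J\}/J,\qquad w=J^{-1/2}\sum_{l>J}e_l.$$

Then $\Gamma=I+rr^\top$. The vector $\gamma^*$ that is uniform on the first $J$ groups satisfies $\Gamma\gamma^*=(1+1/J)\mathbf 1$. It is therefore the minimizer, and $w^\top\beta^*=0$.

We have $\sqrt n(\hat B-B)\Rightarrow Z$, a matrix of independent standard normal entries. Jointly,

$$\sqrt n(\hat\Gamma^{[m]}-\Gamma)\Rightarrow H=B^\top Z'+Z'^\top B+\sqrt{d_0}\,\Xi .$$

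Here $Z'$ has independent $\mathcal N(0,2)$ entries. The symmetric matrix $\Xi$ is independent of $Z'$ and has an independent standard normal lower triangle. The limit of $d_0$ is bounded by an absolute constant.

Put $h=H\gamma^*$. By strong convexity, $\sqrt n(\gamma(\hat\Gamma^{[m]})-\gamma^*)$ converges in law to the minimizer $u$ of

$$\|u\|^2+s^2/J^2+2h^\top u,\qquad s=\sum_{l>J}u_l,$$

subject to $\sum_lu_l=0$ and $u_l\ge0$ for $l>J$. Let $\bar h=J^{-1}\sum_{l\le J}h_l$. The optimality conditions give $u_l=(\bar h-h_l-s/J-s/J^2)_+$ for $l>J$. Summing over these indexes yields

$$3s\ge\sum_{l>J}(\bar h-h_l)_+ .$$

For $l>J$, write $h_l=(1+1/J)(Z'\gamma^*)_0+\zeta_l$, where

$$\zeta_l=(Z'\gamma^*)_l+(Z'^\top\beta^*)_l+\sqrt{d_0}\,(\Xi\gamma^*)_l.$$

The $\zeta_l$ use disjoint entries. They are independent, centered and normal, with variance at least $2$, so $\mathbf P(\zeta_l\le-1)>0.23$. The variable $\bar h-(1+1/J)(Z'\gamma^*)_0$ is centered normal with variance $O(1/J)$. Hence, except with probability $Ce^{-c_0L}$, at least $J/5$ terms in the last sum are at least $1/2$. Then $s\ge J/30$.

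After scaling by $\sqrt n$, the left endpoint of the $m$-th interval converges to

$$s/\sqrt J+w^\top Z\gamma^*-z/\sqrt J,$$

where $z$ is the normal critical value and $w^\top Z\gamma^*\sim\mathcal N(0,1/J)$. This is positive except with probability $Ce^{-c_0L}$. A union bound over $m$ completes the proof, since screening only removes intervals. ∎

## E Proof of Theorem 5

**Lemma 4.** *Let $\mathbb B\subset\mathbb R^d$ be an open ball, and let $F:(0,1)\times\mathbb B\to\mathbb R^q$ be bounded and semialgebraic. For almost every $z\in\mathbb B$, $F(t,z')$ has a limit as $t\downarrow0$ and $z'\to z$.*

*Proof.* We use two facts from van den Dries (1998). A semialgebraic map on an open set is continuous outside a semialgebraic set of smaller dimension. A nonempty semialgebraic set $E$ satisfies $\dim(\bar E\setminus E)<\dim E$.

The discontinuity set of $F$ has dimension at most $d$, so its closure meets $\{t=0\}$ in dimension less than $d$. The graph has dimension $d+1$, so its closure meets $\{t=0\}$ in dimension at most $d$. Thus, for almost every $z$, the map is continuous near $(0,z)$ and has finitely many cluster values there. This cluster set is a decreasing intersection of nonempty compact connected sets. It is therefore a single point. ∎

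**Part (a).** Let $\mathcal G$ be the set of minimizers of $\gamma^\top\Gamma\gamma$, and put $\Delta(\gamma)=W_\gamma(\Gamma)$. First-order optimality gives

$$\Delta(\gamma)\ge\|\Gamma^{1/2}(\gamma-\gamma^*)\|^2. \tag{17}$$

Hence $\mathcal G=\{\gamma\in\Delta^L:\Gamma^{1/2}\gamma=\Gamma^{1/2}\gamma^*\}$ is a polyhedron. Hoffman's error bound says that the distance to a nonempty polyhedron is at most a constant times the violation of its defining constraints. Thus ${\rm dist}(\gamma,\mathcal G)^2\le C_\Gamma\Delta(\gamma)$ on $\Delta^L$.

Let $\gamma=\gamma(A)$, and let $\bar\gamma$ be its nearest point in $\mathcal G$. Optimality of $\gamma$ and the inequality $\|A_+-\Gamma\|_F\le\|A-\Gamma\|_F$ give

$$\Delta(\gamma)\le\langle\Gamma-A_+,\gamma\gamma^\top-\bar\gamma\bar\gamma^\top\rangle\le2\|A-\Gamma\|_F\|\gamma-\bar\gamma\|.$$

Therefore $\|\gamma-\bar\gamma\|\le2C_\Gamma\|A-\Gamma\|_F$. Since $a^\top\bar\gamma=w^\top\beta^*$, the semialgebraic map

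$$(t,H)\mapsto\Big(\gamma(\Gamma+tH),\ \frac{a^\top\gamma(\Gamma+tH)-w^\top\beta^*}{t}\Big)$$

is bounded for bounded $H$. By Lemma 4, it has a limit $(\gamma_0(H),g_0(H))$ for almost every $H$. As $\Omega\succ0$, condition (A2) holds with

$$g(H,x)=x^\top\gamma_0(H)+g_0(H).$$

Under the limit law, $x$ given $H$ is a nondegenerate Gaussian vector, and $\gamma_0(H)\in\Delta^L$ is nonzero. Hence $g(G)$ has no atoms, and Theorem 1 applies.

**Part (b).** The dimension is fixed, so (A5), the Skorokhod representation and (10) imply (★). Apply Section B.3 to $W_{\gamma^*}$ with $c=5/2$. As in the proof of Corollary 1, this gives $\limsup\mathbf P(\gamma^*\notin\hat{\mathcal C})\le2\alpha$. The Wald interval at the nonrandom weight $\gamma^*$ has limiting error $\alpha$. This proves the coverage statement.

Let $e=O_P(n^{-1/2})$ be the largest spectral distance from $\Gamma$ among $\hat\Gamma$ and its replicates, and put $\lambda=\lambda_{\min}(\Gamma)$. For each such error matrix $E$, inequality (17) gives

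$$|\langle E,\gamma\gamma^\top-\gamma^*\gamma^{*\top}\rangle|\le2e\|\gamma-\gamma^*\|\le2e\min\{2,\sqrt{\Delta(\gamma)/\lambda}\}.$$

The analogue of $D'$ is therefore at most $\min(4e,10e^2/\lambda)$. The deterministic part of the proof of Corollary 1 now yields

$$\sup_{\gamma\in\hat{\mathcal C}}\Delta(\gamma)\le30\min(4e,10e^2/\lambda).$$

Finally, Cauchy–Schwarz and (17) give
$$|a^\top(\gamma-\gamma^*)|^2\le w^\top(\Sigma^{\mathbb Q})^{-1}w\cdot\Delta(\gamma).$$
The error of $\hat a$ and the Wald margins add $O_P(n^{-1/2})$, uniformly in $\gamma$. This proves the diameter bound. ∎
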